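\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\en}{\mathsf e}
\newcommand{\be}{\begin{equation}\label}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Lane-Emden system in the half-space]{Unbounded solutions of the Lane-Emden system in the half-space: a counterexample and a Liouville theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Dirichlet problem for the Lane-Emden system in a half-space has positive classical solutions in every dimension $n\ge6$, when $p=q$ is slightly larger than $(n+1)/(n-3)$. This disproves the conjectured Liouville property, also for the scalar equation, so that boundedness on finite strips cannot be dropped in general from the theorem of Li and Souplet. We prove that it can be dropped in dimension three off the Sobolev hyperbola, and in every dimension when $p=q>5$.
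\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $p,q>1$ and $\R^n_+=\{x\in\R^n:x_n>0\}$. This paper deals with the problem
\be{sys}
-\Delta u=v^p,\quad -\Delta v=u^q\quad\hbox{in }\R^n_+,\qquad u=v=0\quad\hbox{on }\partial\R^n_+,
\ee
and with its scalar version
\be{eq}
-\Delta u=u^p\quad\hbox{in }\R^n_+,\qquad u=0\quad\hbox{on }\partial\R^n_+.
\ee
Solutions are understood to be positive and of class $C^2(\R^n_+)\cap C(\overline{\R^n_+})$. They are then $C^2$ up to the boundary. For $p=q$ the two problems are equivalent, since every solution of \eqref{sys} satisfies $u=v$ by \cite[Proposition 4.1]{LS}.

Gidas and Spruck \cite{GS} showed that \eqref{eq} has no solution if $p\le p_S(n):=(n+2)/(n-2)_+$. The same has been conjectured for all $p>1$ (see, e.g., \cite{SV}). For $p>p_S(n)$, the known results assume something about the solution. Bounded solutions were excluded by Dancer \cite{Da} for $p<p_S(n-1)$, by Farina \cite{Fa} in a larger range, and by Chen, Lin and Zou \cite{CLZ} for all $p$. Boundedness was then weakened to monotonicity in $x_n$ \cite{DSS}, to stability outside a compact set \cite{DFP}, and to boundedness on finite strips in all tangential directions but one \cite{SV}.

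For the system, nonexistence without extra assumption follows from the corresponding Liouville theorem in $\R^n$, by \cite{PQS}. The latter can only hold below the Sobolev hyperbola $\frac1{p+1}+\frac1{q+1}=\frac{n-2}n$. It was proved in that range for $n\le4$ in \cite{SZ,PQS,So}, and a proof for all $n$ was announced in \cite{OAI}. For arbitrary $p,q>1$, bounded solutions were excluded in \cite{CLZ}, and Li and Souplet \cite{LS} excluded the solutions which are bounded on each finite strip $\{0<x_n<R\}$. The most recent results cover monotone solutions (Li and Souplet \cite{LS2}) and solutions which are stable outside a compact set (Cheng, Huang and Zou \cite{CHZ}). The question whether any assumption is needed was left open.

\subsection{Main results}

Our first theorem shows that the conjecture is false.

\begin{theorem}\label{T1}
For each integer $N\ge5$ there is $\delta_N>0$ such that, if
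$$n\ge N+1\quad\hbox{and}\quad \frac{N+2}{N-2}<p=q<\frac{N+2}{N-2}+\delta_N,$$
then problems \eqref{sys} and \eqref{eq} have a positive classical solution. This solution has polynomial growth and is bounded outside the slab $\{1<x_n<3\}$.
\end{theorem}

Thus there are solutions in every dimension $n\ge6$, for $p$ just above Dancer's exponent $(n+1)/(n-3)$. Moreover, the hypothesis of \cite{LS} cannot be replaced by boundedness on one finite strip, even together with polynomial growth. Our second theorem removes this hypothesis altogether in two cases.

\begin{theorem}\label{T2}
Problem \eqref{sys} has no positive classical solution if either
\begin{itemize}
\item[(i)] $n=3$, $p,q>1$ and $\frac1{p+1}+\frac1{q+1}\ne\frac13$, or
\item[(ii)] $p=q>5$ and $n$ is arbitrary.
\end{itemize}
\end{theorem}

To our knowledge, these are the first nonexistence results for supercritical exponents which assume nothing about the solution. With \cite{GS}, they prove the scalar conjecture for $n=3$ and all $p>1$. We do not obtain a classification of all triples $(n,p,q)$. In particular the scalar conjecture remains open for $n=4,5$, and we do not treat the case $n=3$, $p\ne q$ on the hyperbola.

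\subsection{Plan of the proofs}

The theorems follow from four propositions. The first one provides solutions of \eqref{eq} in dimension $N+1$ which are invariant under a screw motion.

\begin{proposition}\label{P1}
Let $N\ge5$ and $X=x_1\partial_2-x_2\partial_1$. If $p-p_S(N)>0$ is small enough, the problem
\be{red}
-\Delta u-X^2u=u^p\quad\hbox{in }\R^N_+,\qquad u=0\quad\hbox{on }\partial\R^N_+
\ee
has a positive classical solution with polynomial growth, which is bounded outside $\{1<x_N<3\}$.
\end{proposition}

For the other three, we set $x=(x',x_n)$, $\mathcal C_R=\{|x'|<R,\ 0<x_n<R\}$ and
$$\kappa=\frac{2(p+1)(q+1)}{pq-1},\qquad \en=|\nabla u||\nabla v|+u^{q+1}+v^{p+1},\qquad I(R)=\int_{|x'|<R}(u_{x_n}v_{x_n})(x',0)\,dx'.$$

\begin{proposition}\label{P2}
Let $u,v>0$ solve $-\Delta u=v^p$, $-\Delta v=u^q$ in a ball $B_{2r}\subset\R^n$. Assume either (i), or $n\ge4$, $p=q>5$ and $u=v$. Then, with constants depending only on $n,p,q$,
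\be{int}
\fint_{B_r}\en\le Cr^{-2}\fint_{B_r}u\,\fint_{B_r}v\le C'r^{-\kappa}.
\ee
\end{proposition}

\begin{proposition}\label{P3}
If a solution of \eqref{sys} satisfies \eqref{int} whenever $B_{2r}\subset\R^n_+$, then
\be{bdy}
R^{-1}\int_{\mathcal C_R}\en\le CI(2R)\le C'R^{n-1-\kappa},\qquad R>0.
\ee
\end{proposition}

\begin{proposition}\label{P4}
Let $n\ge4$ and $p=q>(n+1)/(n-3)$. No solution $(u,u)$ of \eqref{sys} satisfies \eqref{bdy}.
\end{proposition}

We now describe the ideas and indicate where the tools come from.

\begin{itemize}
\item[$\bullet$] The solution in Proposition \ref{P1} is an infinite chain of bubbles, placed near the line $\{se_1+2e_N\}$. In $\R^{N+1}_+$ they become helices near a helicoid. The bubbles attract each other, so the chain carries a tension. As the helices get longer, the tension has to grow like a large power of $|s|$, and the bubbles shrink accordingly. The boundary repels the chain, but with a finite total force, so that the chain is only slightly deflected.

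Bubbles for slightly supercritical powers were constructed in \cite{DFM}, and infinite families of bubbles in \cite{LWX}. The use of symmetry to reach a lower dimensional critical exponent appears in \cite{ACP}, and screw motions were used in \cite{DMP} for the Allen-Cahn equation. Our weighted norms are in the spirit of \cite{WY}, and we use local Pohozaev identities as in \cite{PWY}. The main new points are the choice of the configuration, the formulation of the reduced equations through fluxes, which requires only the leading order of each quantity, and the control of the height of the chain by a torque identity.

\item[$\bullet$] For $n=3$, Proposition \ref{P2} uses Sobolev inequalities on spheres, as in \cite{SZ,So}. For $p=q>5$, we deduce from \cite{ADHR} that the energy cannot concentrate on sets of codimension larger than two, whereas a positive superharmonic function cannot be very large on the whole of a set of codimension two. Proposition \ref{P3} is an absorption argument based on Hopf's lemma. Proposition \ref{P4} combines the monotonicity formula with the Pohozaev identity on the hemisphere from \cite{BPV}; see \cite{DFP} for a related blow-down argument.
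\end{itemize}

Section 2 introduces the approximate solutions and Section 3 their balance laws. Propositions \ref{P1} and \ref{P2} are proved in Sections 4 and 5. The remaining proofs are in Section 6.

\section{Approximate solutions}

In Sections 2--4 we take $N\ge5$, $\nu=N-2$, $p_0=1+4/\nu$ and, for small $\tau>0$,
$$p=1+\frac4{\nu-\tau},\qquad \alpha=\frac2{p-1}=\frac{\nu-\tau}2,\qquad\hbox{so that}\quad \frac\nu2-\frac N{p+1}=\frac\tau{N-\tau}.$$
Let $\Gamma=\gamma_N|y|^{-\nu}$ be the fundamental solution of $-\Delta$ in $\R^N$, and let $U=(1+|y|^2/(N\nu))^{-\nu/2}$. Then $U=\Gamma*U^{p_0}$ and $U\sim c_U|y|^{-\nu}$ at infinity. We set $\jx=(1+|x|^2)^{1/2}$, $I_U=\int|\nabla U|^2=\int U^{p_0+1}$, $\omega=|\mathbb S^{N-1}|$, $\zeta=\sum_{k\ge1}k^{-\nu}<5/4$, and we define $\beta>0$ by
\be{beta}
\nu^2\omega c_U^2\zeta\,\beta^\nu=\tau I_U/N.
\ee
The constants $c,C>0$ depend only on $N$. The symbol $o(1)$ refers to $\tau\to0$ and is uniform with respect to all parameters, indices and points. The letter $M$ denotes a large number, kept fixed as $\tau\to0$.

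\subsection{The chain}

Let $\eta\in(0,1/10]$, to be chosen in Section 4. The parameters are four sequences $(\mu_j)_{j\ge1}$, $(b_j)_{j\ge0}$, $(t_j)_{j\ge1}$, $(\vartheta_j)_{j\ge1}$ in $[-\eta,\eta]$. Starting from $\ell_0=\exp(-\tau^{-2})$, $s_1=\ell_0(1+b_0)/2$ and $h_1=2$, define for $j\ge1$
\be{rec}
\begin{gathered}
a_j=(1+s_j^2)^{1/2},\qquad k_j=\frac{s_j+\vartheta_ja_j}{a_j^2},\qquad \ell_j=\ell_{j-1}\exp(-\tau^{-1}\ell_{j-1}k_j),\\
s_{j+1}=s_j+\ell_j(1+b_j),\qquad h_{j+1}=\Pi(h_j+\ell_jt_j),
\end{gathered}
\ee
where $\Pi$ is the projection of $\R$ onto $[1,3]$. This projection will turn out to be inactive. Put
$$\eps_j=\beta\ell_je^{2\mu_j/\nu},\qquad \lambda_j=\eps_j^{\nu-\alpha},\qquad \varrho_j=\ell_j^{1/10}.$$
We extend the chain to $j\in\mathbb Z$ by reflection. Namely, $s_{1-j}=-s_j$, the sequences $a,h,\mu,\eps,\lambda,\varrho$ are invariant under $j\mapsto1-j$, and $\ell,b$ are invariant under $j\mapsto-j$. The actual slopes $\hat t_j=(h_{j+1}-h_j)/\ell_j$ satisfy $|\hat t_j|\le\eta$.

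\begin{lemma}\label{Lchain}
We have $s_j\to\infty$ and $\ell_0^2a_j^{-C/\tau}\le\ell_j\le\ell_0^{1/2}a_j^{-c/\tau}$ for $j\ge0$. For fixed $k,\theta>0$,
\be{small}
\sup_j\,(a_j/\tau)^k\ell_j^\theta+\sum_j(a_j/\tau)^k\ell_j^{1+\theta}=o(1).
\ee
If $|s_i-s_j|\le\tau^2$, then $\ell_i/\ell_j=1+o(1)$ and $a_i/a_j=1+o(1)$.
\end{lemma}

\begin{proof}
We have $|k_i|\le2/a_i$, and $k_i\ge1/(2a_i)$ if $s_i\ge1$. Also
$$\tau\log(\ell_0/\ell_j)=\sum_{i=1}^j\frac{k_i(s_i-s_{i-1})}{1+b_{i-1}}.$$
As long as $\ell_0,\dots,\ell_{j-1}\le1$, this sum lies between $c\log a_j-C$ and $C\log a_j+C$. The bounds on $\ell_j$ follow by induction, and the lower one forces $s_j\to\infty$. The same formula gives the last assertion. Since $\ell_j\le2(s_{j+1}-s_j)$, \eqref{small} follows by comparison with an integral.
\end{proof}

Let $\xi_j=s_je_1+h_je_N$, $A_j=\operatorname{diag}(1,a_j^{-1},1,\dots,1)$, $\sigma_j=(s_j+s_{j+1})/2$, and
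\begin{gather*}
y_j(x)=A_j(x-\xi_j)/\eps_j,\qquad d_j=\eps_j(1+|y_j|),\qquad \cO_j=\{|A_j(x-\xi_j)|<\varrho_j\},\\
\Sigma_j=\R^N_+\cap\{x_1=\sigma_j\},\qquad \Omega_j=\R^N_+\cap\{\sigma_{j-1}<x_1<\sigma_j\}.
\end{gather*}
If $x\in\overline\Omega_j\cap\cO_i$ with $i\ne j$, then $|s_i-s_j|\le\tau^2$. Hence Lemma \ref{Lchain} shows that $\eps_i$ is comparable to $\eps_j$, that $|x_1-s_i|\ge c|i-j|\ell_j$ and that $d_j\le Cd_i+C|i-j|\ell_j$. Thus
\be{sep}
C\varrho_j\ge d_i(x)\ge c\,(d_j(x)+|i-j|\ell_j).
\ee
For $m\in\{\nu,\nu+1\}$, the function $W_m=\tau\jx^{-m}+\sum_i\lambda_id_i^{-m}\one_{\cO_i}$ therefore satisfies
\be{Wm}
W_m\le\tau\jx^{-m}+C\lambda_j\bigl(d_j^{-m}+\ell_j^{-1}(d_j+\ell_j)^{1-m}\bigr)\one_{\{d_j\le C\varrho_j\}}\quad\hbox{in }\overline\Omega_j.
\ee
On $\{d_j\le C\varrho_j\}$ we have $|x_2|\le Ca_j\varrho_j=o(1)$.

\subsection{Potential estimates}

Write
$$\mathcal Lu=\Delta u+X^2u=\operatorname{div}(\mathsf g\nabla u),\qquad |Du|^2=\mathsf g\nabla u\cdot\nabla u=|\nabla u|^2+(Xu)^2,$$
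where $\mathsf g=\mathrm{Id}+\mathsf r\otimes\mathsf r$ and $\mathsf r=(-x_2,x_1,0,\dots,0)$. Let $\rho_t$ be the rotation of angle $t$ in the $(x_1,x_2)$ plane. The lifting $u\mapsto u(\rho_{-t}x)$, $(t,x)\in\R^{N+1}_+$, transforms $\mathcal L$ into the Laplacian and $|Du|$ into the norm of the gradient. Set
$$K_m(x,y)=c_m\int_\R\bigl(|x-\rho_ty|^2+t^2\bigr)^{-(m+1)/2}dt,\qquad c_m^{-1}=\int_\R(1+t^2)^{-(m+1)/2}dt.$$
By the Green formula in $\R^{N+1}_+$, a solution of $-\mathcal Lu=f$ with zero boundary values is
$$Gf(x)=\gamma_N\int_{\R^N_+}\bigl(K_\nu(x,y)-K_\nu(x,\bar y)\bigr)f(y)\,dy,$$
where $\bar y$ is the mirror image of $y$. We have $|Gf|\le C\int K_\nu|f|$ and $|DGf|\le C\int K_{\nu+1}|f|$.

For a function $\varphi$ on $\R^N$, let $[\varphi]_j=\eps_j^{-\alpha-2}\varphi(y_j)\one_{\cO_j}$. We use the weights
$$w(y)=(1+|y|)^{-N-1/2},\qquad w_\infty=\tau\jx^{-N-1/2},\qquad \mathbf w=w_\infty+\sum_j[w]_j.$$
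Let $\eta_1\in(0,1]$. The last parameters are measurable functions $\psi_\infty$ on $\R^N_+$ and $\psi_j$, $j\ge1$, on $\R^N$, with $|\psi_\infty|\le\eta_1$ and $|\psi_j|\le\eta_1w$. They are all even in the variables of index $2,\dots,N-1$, and $\psi_\infty$ is also even in $x_1$. We put $\psi_{1-j}(y)=\psi_j(-y_1,y_2,\dots,y_N)$ and
$$f=\psi_\infty w_\infty+\sum_{j\in\mathbb Z}[U^{p_0}+\psi_j]_j,\qquad u=Gf.$$
Then $|f|\le C\mathbf w$. The next lemma shows that $u$ is well defined. It is even in $x_1,\dots,x_{N-1}$ and belongs to $W^{2,r}_{loc}(\overline{\R^N_+})$ for all $r<\infty$.

\begin{lemma}\label{Lpot}
We have $|u|\le CW_\nu$, $|Du|\le CW_{\nu+1}$ and
\be{exp}
u=\sum_i\eps_i^{-\alpha}\bigl(U+\Gamma*\psi_i+o(1)U\bigr)(y_i)\,\one_{\cO_i}+O(\tau).
\ee
\end{lemma}

\begin{proof}
Since $w_\infty$ is radial, $\int K_mw_\infty\le\int_{\R^N}|x-y|^{-m}w_\infty(y)\,dy\le C\tau\jx^{-m}$. Next, $|x-y|\le|x-\rho_ty|+|t||y|$ gives
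\be{Kfar}
K_m(x,y)\le C\langle y\rangle^m|x-y|^{-m}.
\ee
Now let $y\in\cO_i$. For $|t|\le\varrho_i$ we have $|\rho_ty-y-ts_ie_2|\le Ca_i\varrho_i|t|=o(1)|t|$. Hence $|x-\rho_ty|^2+t^2$ equals $1+o(1)$ times
$$|x-y-ts_ie_2|^2+t^2=|A_i(x-y)|^2+a_i^2(t-t_*)^2,\qquad t_*=s_i(x_2-y_2)/a_i^2.$$
Both expressions are at least $t^2$ for all $t$. Consequently, for all $x\in\R^N_+$,
\be{Knear}
K_m(x,y)=(1+o(1))\,a_i^{-1}|A_i(x-y)|^{-m}+O(\varrho_i^{-m}),\qquad K_\nu(x,\bar y)\le C.
\ee
Note that $\int[w]_i\le Ca_i\lambda_i$ and $|\cdot|^{-m}*w\le C(1+|\cdot|)^{-m}$. Using \eqref{Knear} for $\jx\le Ca_i$ and \eqref{Kfar} otherwise, we get
$$\int K_m(x,y)[w]_i(y)\,dy\le C\lambda_id_i^{-m}\one_{\cO_i}+Ca_i^{m+1}\lambda_i\varrho_i^{-m}\jx^{-m}.$$
Since $\nu\ge3$, we have $\lambda_i\varrho_i^{-m}\le C\ell_i^{11/10}$, so that $\sum_ia_i^{m+1}\lambda_i\varrho_i^{-m}\le\tau$ by \eqref{small}. This proves the two bounds. Finally, for $|\varphi|\le Cw$, \eqref{Knear} gives
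$$G[\varphi]_i=\eps_i^{-\alpha}\bigl(\Gamma*\varphi+o(1)U\bigr)(y_i)\,\one_{\cO_i}+O(a_i\lambda_i\varrho_i^{-\nu}).$$
Here the errors due to the truncations to $\cO_i$ are included in the last term. Summing over $i$ yields \eqref{exp}.
\end{proof}

Define $\cK\varphi=p_0U^{p_0-1}\,\Gamma*\varphi$ and the remainder $\cR=u_+^p-\sum_j[U^{p_0}+\cK\psi_j]_j$.

\begin{lemma}\label{Lrem}
We have $|\cR|\le(C\eta_1^2+o(1))\,\mathbf w$, uniformly for $\eta_1\in(0,1]$.
\end{lemma}

\begin{proof}
Let $x\in\overline\Omega_j$. We have $|[U^{p_0}+\cK\psi_i]_i|\le C(\eps_i/d_i)^{3/2}[w]_i$. By \eqref{sep}, the terms with $i\ne j$ thus contribute $o(1)\mathbf w$ to $\cR$.

Assume first $d_j\ge M\eps_j$, and let $\gamma=\nu-\frac5{2(p-1)}\ge\frac{3\nu}8\ge\frac98$. Since $[w]_i=\lambda_i\eps_i^{1/2}d_i^{-N-1/2}\one_{\cO_i}$, H\"older's inequality and \eqref{sep} give
$$\Bigl(\sum_i\lambda_id_i^{-\nu}\one_{\cO_i}\Bigr)^p\le\Bigl(\sum_i[w]_i\Bigr)\Bigl(\sum_i(\eps_i/d_i)^\gamma\one_{\cO_i}\Bigr)^{p-1}\le(M^{-\gamma}+C\beta^\gamma)^{p-1}\mathbf w.$$
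Also $(\tau\jx^{-\nu})^p=o(1)w_\infty$. Hence $|\cR|\le(CM^{-c}+o(1))\mathbf w$.

If $d_j\le M\eps_j$, then \eqref{exp} and \eqref{sep} give $\eps_j^\alpha u=(U+\Gamma*\psi_j)(y_j)+o(1)$, where $|\Gamma*\psi_j|\le C\eta_1U$. By Taylor's formula, $|u_+^p-[U^{p_0}+\cK\psi_j]_j|\le(C\eta_1^2+o(1))[w]_j$, with $C$ independent of $M$. As $M$ is arbitrary, the lemma follows.
\end{proof}

From now on we fix $\eta_1=\eta_1(\tau)$, tending to $0$ so slowly that
\be{rem}
|\cR|\le C\eta_1^2\,\mathbf w.
\ee
Define the normalized chain by $z_0=0$ and $z_{i+1}-z_i=(1+b_i)e_1+\hat t_ie_N$. For $j\ge0$, put
$$\Lambda_j=c_U(\beta\ell_j)^{\nu-\alpha}\ell_j^{-\nu},\qquad \tilde u_j(y)=\Lambda_j^{-1}u(\xi_j+\ell_jA_j^{-1}y),\qquad v_j(y)=\sum_ie^{\mu_i}|y+z_j-z_i|^{-\nu}.$$
In this variable $y$ the coefficient matrix becomes $A_j\mathsf gA_j$, which is $\mathrm{Id}+O(a_j^2\ell_j)$ in $C^1$ on bounded sets, because $A_j\mathsf g(\xi_j)A_j=\mathrm{Id}$.

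\begin{lemma}\label{Lprof}
(i) $\eps_j^\alpha u(\xi_j+\eps_jA_j^{-1}y)=U(y)+o(1)$ in $C^1(\{|y|\le M\})$.

(ii) $\tilde u_j=v_j+o(1)$ in $C^1(\{|y|\le M,\ \min_i|y+z_j-z_i|\ge1/10\})$.
\end{lemma}

\begin{proof}
Both statements hold in $C^0$, on slightly larger sets, by \eqref{exp}, $\eta_1=o(1)$ and Lemma \ref{Lchain}. For (ii), note that $\Lambda_j^{-1}=o(1)$, that the terms with $|i-j|>M'$ contribute $O(M'^{\,1-\nu})$ for large $M'$, and that for the other ones
$$c_U\lambda_i=(1+o(1))\Lambda_j\ell_j^\nu e^{\mu_i},\qquad \ell_j^{-1}(\xi_i-\xi_j)=z_i-z_j+o(1).$$
Since $|f|\le C\mathbf w$, the rescaled equations have bounded right hand sides on these sets. The rescaled functions are thus bounded in $C^{1,1/2}$, and we conclude by interpolation.
\end{proof}

\section{Balance laws}

Set
$$\cE=-\mathcal Lu-u_+^p,\qquad S_{ik}=\Bigl(\frac{|Du|^2}2-\frac{u_+^{p+1}}{p+1}\Bigr)\delta_{ik}-(\mathsf g\nabla u)_i\,\partial_ku.$$
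A direct computation gives
\be{div}
\sum_i\partial_iS_{i1}=\cE\,\partial_1u+Xu\,\partial_2u,\qquad \sum_i\partial_iS_{iN}=\cE\,\partial_Nu.
\ee
On $\{x_N=0\}$ we have $S_{N1}=0$ and $S_{NN}=-\frac12(\partial_Nu)^2$. With $\mathcal B_j=\{|A_j(x-\xi_j)|<\ell_j/4\}\subset\Omega_j$, define
\begin{gather*}
T_j=\int_{\Sigma_j}S_{11},\qquad V_j=\int_{\Sigma_j}S_{1N}+\frac12\int_{\{0<x_1<\sigma_j,\ x_N=0\}}(\partial_Nu)^2\qquad(j\ge0),\\
Q_j=\int_{\Omega_j}Xu\,\partial_2u,\qquad P_j=\int_{\mathcal B_j}\cE\Bigl((x-\xi_j)\cdot\nabla u+\frac\nu2u\Bigr)\qquad(j\ge1).
\end{gather*}
By Lemma \ref{Lpot}, $|S_{ik}|\le C\jx^{-2\nu-1}$ outside a bounded subset of each slab. So these integrals converge, and
\be{bal}
\int_{\Omega_j}\cE\,\partial_1u=T_j-T_{j-1}-Q_j,\qquad \int_{\Omega_j}\cE\,\partial_Nu=V_j-V_{j-1}.
\ee
Moreover $V_0=0$, since $u$ is even in $x_1$. We shall compare these quantities with
$$\mathsf P_j=\sum_{i\ne j}\frac{e^{\mu_i+\mu_j}}{|z_i-z_j|^\nu},\qquad \mathsf F_j=\sum_{i\le j<k}e^{\mu_i+\mu_k}\frac{z_k-z_i}{|z_k-z_i|^{\nu+2}}.$$
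The relevant sizes are $E_j=N^{-1}I_U\,a_j(\beta\ell_j)^\tau$ and $T_j^*=\tau E_j/\ell_j$. By \eqref{beta} and \eqref{small},
\be{norm}
\nu^2\omega\zeta\,a_j\Lambda_j^2\ell_j^\nu=\tau E_j,\qquad \Lambda_j^{p-1}\ell_j^2\le C\beta^2,\qquad \ell_j=o(1)E_j/a_j,\qquad T_j^*\ge\ell_j^{-3/4}.
\ee

\begin{lemma}\label{Lbal}
We have
\begin{align}
\zeta(T_je_1+V_je_N)/T_j^*&=\mathsf F_j+o(1),&&j\ge0,\label{b1}\\
a_j(T_j^*-T_{j-1}^*-Q_j)/E_j&=\vartheta_j+o(1),&&j\ge1,\label{b2}\\
2\zeta P_j/(\tau E_j)&=\mathsf P_j-2\zeta+o(1),&&j\ge1,\label{b3}
\end{align}
as well as
\be{b4}
\int_{\Omega_j}|Du|^2\le CE_j,\qquad \int_{\Sigma_j}|x_N-h_j||S_{11}|\le C\varrho_jT_j^*.
\ee
\end{lemma}

\begin{proof}
{\bf Step 1.} {\it The fluxes.} On $\Sigma_j$ we have $d_j\ge c\ell_j$. Also $(\mathsf g\nabla u)_1=\partial_1u-x_2Xu$ and $(\nu-1)(p+1)\ge2\nu$. Hence Lemma \ref{Lpot}, \eqref{Wm} and \eqref{norm} give
$$|S_{1k}|\le C\Lambda_j^2\ell_j^{-2}(\ell_j/d_j)^{2\nu}\one_{\{d_j\le C\varrho_j\}}+C\tau^2\jx^{-2\nu-1}\quad\hbox{on }\Sigma_j.$$
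This proves the second part of \eqref{b4}. It also shows that the region $\{d_j\ge M\ell_j\}$ contributes at most $(CM^{1-\nu}+o(1))T_j^*$ to the fluxes. The boundary term in $V_j$ is $O(\tau^2)$, as no $\cO_i$ meets $\{x_N=0\}$. On $\Sigma_j\cap\{d_j\le M\ell_j\}$ we use Lemma \ref{Lprof}(ii), the term $u_+^{p+1}$ being of relative size $O(\beta^2)$. Since $M$ is arbitrary, we obtain
$$T_je_1+V_je_N=a_j\Lambda_j^2\ell_j^{\nu-1}\Bigl(\int_{\{y_1=(1+b_j)/2\}}\bigl(\tfrac12|\nabla v_j|^2e_1-\partial_1v_j\nabla v_j\bigr)+o(1)\Bigr).$$
The last integral equals $\nu^2\omega\,\mathsf F_j$. Indeed, if $v_j$ is replaced by a finite partial sum, we apply the divergence theorem on the left of the hyperplane. Each pole $z_i$ there contributes $\nu\omega e^{\mu_i}$ times the gradient of the other terms at that pole, and the interactions between two such poles cancel. The full sum follows by dominated convergence. This proves \eqref{b1}.

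{\bf Step 2.} {\it The source term.} The slab $\Omega_j$ has width $O(\ell_j)$. By \eqref{Wm}, for $M\ge1$,
$$\int_{\Omega_j\cap\{d_j\ge M\eps_j\}}|Du|^2\le C(M^{-\nu}+\beta^\nu)E_j+C\tau^2\ell_j.$$
Taking $M=1$ gives the first part of \eqref{b4}. On $\{d_j\le C\varrho_j\}$, the identity $x_1\partial_2u=Xu+x_2\partial_1u$ implies $|\partial_2u|\le C|Du|/a_j$. The rest of $\Omega_j$ contributes $O(\tau^2\ell_j)$ to $Q_j$. Thus the region $\{d_j\ge M\eps_j\}$ contributes at most $(CM^{-\nu}+o(1))E_j/a_j$. On $\{d_j\le M\eps_j\}$ we write $Xu\,\partial_2u=x_1(\partial_2u)^2-x_2\partial_1u\,\partial_2u$ and use Lemma \ref{Lprof}(i). Since $\int(\partial_2U)^2=I_U/N$, we get
$$Q_j=E_j\bigl(s_j/a_j^2+o(1)/a_j\bigr).$$
On the other hand, \eqref{rec} gives $\log(T_j^*/T_{j-1}^*)=(1-\tau)\tau^{-1}\ell_{j-1}k_j+O(\ell_j/a_j)$. Hence $T_j^*-T_{j-1}^*=E_j(k_j+o(1)/a_j)$, and \eqref{b2} follows.

{\bf Step 3.} {\it The Pohozaev identity.} Integrating by parts in the rescaled variable, we find
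\begin{align*}
P_j={}&-\frac\tau{N-\tau}\int_{\mathcal B_j}u_+^{p+1}+O\Bigl(a_j^2\ell_j\int_{\mathcal B_j}|Du|^2\Bigr)\\
&+a_j\Lambda_j^2\ell_j^\nu\Bigl(\int_{|y|=1/4}\Bigl[\frac{|y|}2|\nabla\tilde u_j|^2-\partial_r\tilde u_j\Bigl(y\cdot\nabla\tilde u_j+\frac\nu2\tilde u_j\Bigr)\Bigr]+o(1)\Bigr).
\end{align*}
The second term comes from the derivatives of the coefficients, and is $o(1)\tau E_j$ by \eqref{b4} and \eqref{small}. The $o(1)$ accounts for the coefficients and for $u_+^{p+1}$ on the sphere. In $\mathcal B_j$ we have $\eps_j^\alpha|u|\le CU(y_j)$ by \eqref{Wm}. So Lemma \ref{Lprof}(i) shows that the first term is $-(1+o(1))\tau E_j$. For a function $\lambda|y|^{-\nu}+H$ with $H$ harmonic, the integral over the sphere does not depend on the radius and equals $\frac12\nu^2\omega\lambda H(0)$. For $v_j$, this is $\frac12\nu^2\omega\mathsf P_j$. Now \eqref{b3} follows from Lemma \ref{Lprof}(ii) and \eqref{norm}.
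\end{proof}

\begin{lemma}\label{Llin}
There is an isomorphism $\mathcal A$ of $\ell^\infty(\mathbb Z)^2$, depending only on $N$, such that $\mathcal A$ and $\mathcal A^{-1}$ are convolutions with summable kernels, and
$$\bigl(\mathsf P_j-2\zeta,\ \mathsf F_j\cdot e_1-\zeta\bigr)_{j\in\mathbb Z}=\mathcal A(\mu,b)+O(\eta^2)\quad\hbox{in }\ell^\infty.$$
Moreover $|\mathsf F_j\cdot e_N-\hat t_j|\le\eta/4+C\eta^2$.
\end{lemma}

\begin{proof}
For $i<k$, let $m_{ik}=m_{ki}=\mu_i+\mu_k$, and let $\bar b_{ik}=\bar b_{ki}$ be the mean of $b_i,\dots,b_{k-1}$. Taylor's formula gives the expansion, with
$$\mathcal A(\mu,b)_j=\Bigl(\sum_{i\ne j}\frac{m_{ij}-\nu\bar b_{ij}}{|i-j|^\nu},\ \sum_{i\le j<k}\frac{m_{ik}-(\nu+1)\bar b_{ik}}{(k-i)^{\nu+1}}\Bigr).$$
This is a convolution with a summable matrix kernel. For real $\mu,b\in\ell^2$,
$$\bigl\langle\mathcal A(\mu,b),(\mu,-\nu b)\bigr\rangle=\sum_{i<k}\frac{(m_{ik}-\nu\bar b_{ik})^2+\nu\bar b_{ik}^2}{(k-i)^\nu}\ge c\bigl(\|\mu\|_2^2+\|b\|_2^2\bigr).$$
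For the inequality, keep the terms with $k-i\le2$ and use $2\mu_i=m_{i,i+1}+m_{i,i+2}-m_{i+1,i+2}$. Thus $\mathcal A$ is bounded below on $\ell^2$, so its symbol is invertible at every frequency. By Wiener's lemma, the inverse has a summable kernel.

Finally, up to $O(\eta^2)$, $\mathsf F_j\cdot e_N$ is the sum over $i\le j<k$ of $(k-i)^{-\nu-1}$ times the mean of $\hat t_i,\dots,\hat t_{k-1}$. The term $(i,k)=(j,j+1)$ is $\hat t_j$, and the others add up to at most $(\zeta-1)\eta$ in absolute value.
\end{proof}

\section{Construction of the solution: proof of Proposition \ref{P1}}

\subsection{The linearized operator}

Let $\mathbb B$ be the space of functions $\varphi$ on $\R^N$, even in $y_2,\dots,y_{N-1}$, such that $\varphi/w\in L^\infty$. Put $Z_0=y\cdot\nabla U+\frac\nu2U$, $Z_1=\partial_1U$ and $Z_N=\partial_NU$. The index $k$ below runs over $\{0,1,N\}$.

\begin{lemma}\label{LT}
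There is a bounded linear map $\mathcal T:\mathbb B\to\mathbb B$, sequentially continuous for the weak-$*$ topology, such that $(\mathrm{Id}-\cK)\mathcal T\varphi-\varphi$ is a linear combination of the $Z_k\one_{B_1}$ for each $\varphi\in\mathbb B$.
\end{lemma}

\begin{proof}
The operator $\cK$ is compact on $\mathbb B$, since $|\cK\varphi|\le C\|\varphi\|(1+|y|)^{-N-2}$ and $\Gamma*\varphi$ is bounded in $C^1$. The solutions in $D^{1,2}(\R^N)$ of $-\Delta Z=p_0U^{p_0-1}Z$ are spanned by $Z_0$ and the derivatives $\partial_iU$ (see \cite{BE}). Hence the kernel of $\mathrm{Id}-\cK$ is spanned by the $U^{p_0-1}Z_k$. Its range is contained in $\{\int\varphi Z_k=0\ \forall k\}$, and equals this space by the Fredholm alternative. The matrices $(\int_{B_1}Z_kZ_l)$ and $(\int U^{p_0-1}Z_kZ_l)$ are diagonal and positive. So there is a unique solution $\mathcal T\varphi$ which is orthogonal to the $Z_k$, and $\mathcal T$ is bounded. This characterization passes to weak-$*$ limits, which gives the continuity.
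\end{proof}

\subsection{Proof of Proposition \ref{P1}}

{\bf Step 1.} {\it The fixed point.} Let $\mathcal X$ be the set of all parameters $(\mu,b,t,\vartheta,\psi)$. We use the product topology, with the weak-$*$ topology for $\psi_\infty$ and each $\psi_j$. Then $\mathcal X$ is convex, compact and metrizable. Extend $P_j/E_j$ by $j\mapsto1-j$ and $T_j/T_j^*$ by $j\mapsto-j$; the operator $\mathcal A$ commutes with this reflection. Define new parameters by
\begin{gather*}
(\mu',b')=(\mu,b)-\mathcal A^{-1}\Bigl(\frac{2\zeta P_j}{\tau E_j},\ \frac{\zeta T_j}{T_j^*}-\zeta\Bigr)_{j\in\mathbb Z},\\
t_j'=\hat t_j-\frac{\zeta V_j}{T_j^*},\qquad \vartheta_j'=\vartheta_j-\frac{a_j}{E_j}(T_j^*-T_{j-1}^*-Q_j),\qquad \psi_\infty'=\frac{\cR}{\mathbf w},\qquad \psi_j'=\mathcal T\varphi_j.
\end{gather*}
Here $\varphi_j$ is supported in $\{|y|<\varrho_j/\eps_j\}$ and is defined by $[\varphi_j]_j=(\cR/\mathbf w)[w]_j$. By Lemmas \ref{Lbal}, \ref{Llin}, \ref{LT} and \eqref{rem}, the entries of $\mu',b',t',\vartheta'$ are bounded by $\eta/4+C\eta^2+o(1)$, and $|\psi_\infty'|+|\psi_j'|/w\le C\eta_1^2$. We fix $\eta$ small, and then take $\tau$ small. We thus obtain a map from $\mathcal X$ to itself.

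This map is continuous. Indeed, consider a convergent sequence in $\mathcal X$, with $\tau$ fixed. Each $\ell_j,\xi_j,\eps_j$ converges. By Lemma \ref{Lchain}, a bounded set meets a bounded number of sets $\cO_j$, and the contribution to $Gf$ of the far away part of $f$ is uniformly small. Hence $f$ converges weakly-$*$ on bounded sets and $u$ converges in $C^1_{loc}(\overline{\R^N_+})$. Therefore $P_j$ converges, and so do $T_j,V_j,Q_j$, by Lemma \ref{Lpot} and dominated convergence. The functions $\cR/\mathbf w$ and $\varphi_j/w$ converge boundedly a.e. It remains to use the continuity of $\mathcal T$ and the summability of the kernel of $\mathcal A^{-1}$.

The Schauder-Tychonoff theorem now provides a fixed point. At this point, $T_0=T_0^*$ and
\be{fix}
P_j=0,\qquad T_j=T_j^*,\qquad T_j-T_{j-1}=Q_j,\qquad \zeta V_j=(\hat t_j-t_j)T_j^*\qquad(j\ge1).
\ee
Also $\psi_j=\cK\psi_j+\varphi_j+\sum_kc_{jk}Z_k\one_{B_1}$ for some numbers $c_{jk}$, and $\psi_\infty w_\infty+\sum_j[\varphi_j]_j=\cR$. By the definitions of $f$ and $\cR$, this gives
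$$\cE=f-u_+^p=\sum_kc_{jk}[Z_k\one_{B_1}]_j\quad\hbox{in }\Omega_j,\quad j\ge1.$$

{\bf Step 2.} {\it Vanishing of the multipliers.} Let $J\ge0$ and assume that
\be{HJ}
\hat t_j=t_j\quad\hbox{for }1\le j\le J.
\ee
Then $V_0=\dots=V_J=0$. Let $1\le j\le J$. By \eqref{bal} and \eqref{fix}, $\cE$ is orthogonal in $\Omega_j$ to $(x-\xi_j)\cdot\nabla u+\frac\nu2u$, $\partial_1u$ and $\partial_Nu$. By Lemma \ref{Lprof}(i), after rescaling, these functions are $Z_0,Z_1,Z_N$ up to $o(1)$ on $B_1$. Hence $c_{jk}=0$ for all $k$, that is, $\cE=0$ in $\{0<x_1<\sigma_J\}$.

{\bf Step 3.} {\it The height of the chain.} We still assume \eqref{HJ}. Set
$$q_j=T_j^{-1}\int_{\Sigma_j}x_NS_{11},\qquad\hbox{so that}\quad |q_j-h_j|\le C\varrho_j$$
by \eqref{b4}. For $1\le j\le J$, we integrate the divergence of $(x_N-q_{j-1})(S_{i1})_i$ over $\Omega_j$. Using \eqref{div} and $S_{N1}=S_{1N}-x_2Xu\,\partial_Nu$, we obtain the torque identity
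$$T_j(q_j-q_{j-1})=\int_{\Omega_j}\Bigl(S_{1N}-x_2Xu\,\partial_Nu+(x_N-q_{j-1})Xu\,\partial_2u\Bigr).$$
For $0<\sigma<\sigma_J$, \eqref{div} gives
$$\int_{\{x_1=\sigma\}}S_{1N}=-\frac12\int_{\{0<x_1<\sigma,\ x_N=0\}}(\partial_Nu)^2=O(\tau^2).$$
So the first term contributes $O(\tau^2\ell_j)$. The other two are bounded by $Ca_j\varrho_j|Du|^2$ on $\{d_j\le C\varrho_j\}$, and by $C\tau^2\jx^{-2\nu-1}$ elsewhere. By \eqref{b4} and \eqref{norm},
$$|q_j-q_{j-1}|\le\frac{C(a_j\varrho_jE_j+\tau^2\ell_j)}{T_j^*}\le C\tau^{-1}a_j\ell_j^{11/10}+C\ell_j^{7/4}.$$
Summing and using \eqref{small} and $h_0=2$, we get $h_J=2+o(1)$, uniformly in $J$. Hence $h_{J+1}+\ell_{J+1}t_{J+1}=2+o(1)\in(1,3)$, and so $\hat t_{J+1}=t_{J+1}$. Since \eqref{HJ} is void for $J=0$, it holds for all $J$ by induction.

{\bf Step 4.} {\it Conclusion.} By Step 2 and evenness, $f=u_+^p$. As $f\not\equiv0$ by Lemma \ref{Lprof}(i), we have $u=Gf>0$. By elliptic regularity, $u$ is a classical solution of \eqref{red}. By Step 3, all the sets $\cO_j$ lie in $\{1<x_N<3\}$, and thus $u\le C\tau$ outside this slab. Finally $u\le C\eps_j^{-\alpha}$ in $\overline\Omega_j$ by \eqref{Wm}, so the lower bound on $\ell_j$ in Lemma \ref{Lchain} gives polynomial growth. \qed

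\section{Interior energy estimate: proof of Proposition \ref{P2}}

From now on, constants depend on $n,p,q$, and the notation of Sections 2--4 is no longer in force. The equations are invariant under $(u,v)\mapsto(r^{\kappa/(q+1)}u(r\,\cdot),r^{\kappa/(p+1)}v(r\,\cdot))$, and $\frac\kappa{q+1}+\frac\kappa{p+1}=\kappa-2$. The tensor
$$\mathbb T=\Bigl(\nabla u\cdot\nabla v-\frac{u^{q+1}}{q+1}-\frac{v^{p+1}}{p+1}\Bigr)\mathrm{Id}-\nabla u\otimes\nabla v-\nabla v\otimes\nabla u$$
is divergence free, and $|\mathbb T|\le C\en$. We shall use the following standard iteration lemma. If $\phi\ge0$ is bounded on $[2,3]$ and $\phi(r)\le\frac12\phi(r')+C(r'-r)^{-C}$ for $2\le r<r'\le3$, then $\phi(2)\le C'$.

Consider a solution in $B_{20}$, and let $\bar u,\bar v$ be the means over $B_1$. By the weak Harnack inequality, the mean and the infimum of $u$ on any fixed relatively compact ball are comparable to $\bar u$, and similarly for $v$. Testing the equations with a cutoff function and using Jensen's inequality, we get
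\be{L1}
c\bar v^p\le\int_{B_3}v^p\le C\bar u,\qquad c\bar u^q\le\int_{B_3}u^q\le C\bar v,\qquad\hbox{hence}\quad \bar u+\bar v\le C.
\ee
By scaling and covering, it thus suffices to show that $\int_{B_{1/4}}\en\le C\bar u\bar v$.

\subsection{The case $n=3$}

Let $2\le\rho\le3$. We integrate over $B_\rho$ the identity
$$\operatorname{div}(\mathbb Tx)=\nabla u\cdot\nabla v-\frac{3u^{q+1}}{q+1}-\frac{3v^{p+1}}{p+1}.$$
The integrals of $\nabla u\cdot\nabla v$, $u^{q+1}$ and $v^{p+1}$ over $B_\rho$ differ only by boundary terms. Since $\frac3{p+1}+\frac3{q+1}\ne1$, we obtain
\be{poh}
\int_{B_\rho}(u^{q+1}+v^{p+1})\le C\int_{\partial B_\rho}\bigl(\en+u|\nabla v|+v|\nabla u|\bigr).
\ee
Let $\mathcal N(r)=1+(\bar u\bar v)^{-1}\int_{B_r}(u^{q+1}+v^{p+1})$ and $2\le r<r'\le3$. By \eqref{L1}, the norm of $v^p$ is at most $C\bar u$ in $L^1(B_{r'})$, and at most $C\bar u\,\mathcal N(r')$ in $L^{(p+1)/p}(B_{r'})$. A similar statement holds for $u^q$. Given $\theta>0$, we can thus choose $s>1$ so close to $1$ that
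$$\bar u^{-1}\|v^p\|_{L^s(B_{r'})}+\bar v^{-1}\|u^q\|_{L^s(B_{r'})}\le C\mathcal N(r')^\theta.$$
We now use interior $W^{2,s}$ estimates, Fubini's theorem and the embeddings $W^{2,s}(\mathbb S^2)\subset L^\infty$, $W^{1,s}(\mathbb S^2)\subset L^2$. They provide $\rho\in(r,r')$ such that
$$\|u\|_{L^\infty(\partial B_\rho)}+\|\nabla u\|_{L^2(\partial B_\rho)}\le C(r'-r)^{-C}\bar u\,\mathcal N(r')^\theta,$$
together with the same estimate for $v$. Since $\bar u^{q+1}+\bar v^{p+1}\le C\bar u\bar v$, \eqref{poh} gives $\mathcal N(r)\le C(r'-r)^{-C}\mathcal N(r')^{1/2}$ if $\theta$ is small. By Young's inequality and the iteration lemma, $\mathcal N(2)\le C$.

It remains to bound the gradient term. In $B_1$ we have $|\nabla u(x)|\le C\int_{B_2}|x-y|^{-2}v^p(y)\,dy+C\bar u$, and similarly for $v$. Also $\int_{\R^3}|x-y|^{-2}|x-z|^{-2}dx=C|y-z|^{-1}$. Finally, comparison with the Green function of $B_3$ gives $\int_{B_2}|y-z|^{-1}u^q(z)\,dz\le C(v(y)+\bar v)$ in $B_2$. Therefore
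$$\int_{B_1}|\nabla u||\nabla v|\le C\int_{B_2}v^p(v+\bar v)+C\bar u\bar v\le C\bar u\bar v.$$

\subsection{The case $p=q>5$}

Here $u=v$ and $\kappa=2(p+1)/(p-1)<3$. Put
$$\alpha=\frac2{p-1},\qquad \gamma=\frac\alpha{2\kappa},\qquad \Theta(x,r)=r^{\kappa-n}\int_{B_r(x)}\en,\qquad m(x,r)=r^\alpha\fint_{B_r(x)}u.$$
We use two known results.
\begin{itemize}
\item[(a)] (\cite{Pa}; see also \cite{WW}.) Let $p>p_S(n)$. There is $\eps_*>0$ such that a positive classical solution in $B_r(x)$ with $\Theta(x,r)<\eps_*$ satisfies $u\le Cr^{-\alpha}$ in $B_{r/2}(x)$.
\item[(b)] (\cite[Theorem 1.3]{ADHR}, for the divergence operator.) Let $\mathbb M$ be a divergence free matrix valued measure in an open set. If $d\mathbb M/d|\mathbb M|$ has rank at least $l$, $|\mathbb M|$-a.e., then $|\mathbb M|$ vanishes on $\mathcal H^l$-null sets.
\end{itemize}
We claim that
\be{claim}
(8-|x|)\,\Theta(x,r)^\gamma/m(x,r)\le C\qquad\hbox{whenever } 0<8r\le8-|x|\hbox{ and }\Theta(x,r)\ge\eps_*.
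\ee
This implies the result. Indeed, if $\Theta(0,1)\ge\eps_*$, then \eqref{claim} and \eqref{L1} give $\bar u\ge c$ and $\Theta(0,1)\le C$. Otherwise $u\le C$ in $B_{1/2}$ by (a), and the Harnack inequality and gradient estimates give $\en\le C\bar u^2$ in $B_{1/4}$.

{\bf Step 1.} {\it Rescaling.} For each solution, the supremum of the left hand side of \eqref{claim} is finite, since the radii involved are bounded below. Assume that it tends to infinity along a sequence of solutions. For each of them we pick a pair $(x,r)$ achieving half of the supremum, and we rescale this pair to $(0,1)$. We obtain solutions $u_k$ in $B_8$. Denote by $\Theta_k(x,r),m_k(x,r)$ the associated quantities, and by $\Theta_k,m_k$ their values at $(0,1)$. Then $\Theta_k\ge\eps_*$, $m_k\le C$ and $\Theta_k^\gamma/m_k\to\infty$, hence $m_k^2/\Theta_k\to0$. Moreover, for $|x|\le2$ and $r\le1/2$,
\be{alt}
\hbox{either}\quad\Theta_k(x,r)<\eps_*\quad\hbox{or}\quad \Theta_k(x,r)^\gamma/m_k(x,r)\le3\Theta_k^\gamma/m_k.
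\ee

{\bf Step 2.} {\it The limit measure.} Taking $r=1/2$ in \eqref{alt}, we see that $\int_{B_2}(|\nabla u_k|^2+u_k^{p+1})\le C\Theta_k$. Interpolating between $L^1$ and $H^1$ gives $\int_{B_2}u_k^2=o(\Theta_k)$. Now $\Delta(u_k^2/2)=|\nabla u_k|^2-u_k^{p+1}$. So, along a subsequence, $|\nabla u_k|^2/\Theta_k$ and $u_k^{p+1}/\Theta_k$ converge to the same measure $\mu$ in $B_2$, and $\mu(\overline B_1)>0$. Also $\nabla u_k\otimes\nabla u_k/\Theta_k\to A\mu$, where $A(x)$ is a nonnegative symmetric matrix of trace $1$. Passing to the limit in $\operatorname{div}\mathbb T=0$ yields
$$\operatorname{div}\bigl((\mathrm{Id}-\kappa A)\mu\bigr)=0.$$
Since $\kappa<3$, at most two eigenvalues of $A$ are equal to $1/\kappa$. By (b), $\mu$ vanishes on $\mathcal H^{n-2}$-null sets.

We have $\liminf_{r\to0}r^{-n}\mu(B_r(x))>0$ for $\mu$-a.e.\ $x$. So there are a compact set $K\subset\overline B_1$ with $\mu(K)>0$ and $c_1>0$ such that $\mu(B_r(x))\ge c_1r^n$ for $x\in K$ and $r\le1/2$. As $\mathcal H^{n-2}(K)>0$, Frostman's lemma gives a probability measure $\omega$ on $K$ with $\omega(B_r(x))\le C_1r^{n-2}$ for all balls. The constants below may depend on $c_1,C_1$, but not on $r$ or $k$.

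{\bf Step 3.} {\it The contradiction.} Fix $r\in(0,1/2)$. As in \eqref{L1}, $\int_{B_3}u_k^p\le Cm_k$. Writing $u_k$ as a Newtonian potential plus a harmonic function, we get
$$\fint_{B_r(x)}u_k\le C\int_{B_3}(r+|x-y|)^{2-n}u_k^p(y)\,dy+Cm_k,\qquad x\in K.$$
Integrating with respect to $\omega$, we find $x_k\in K$ such that
$$m_k(x_k,r)\le Cr^\alpha\log(1/r)\,m_k.$$
Along a subsequence, $x_k\to x_*\in K$. For large $k$ we then have
$$\int_{B_{r/2}(x_k)}u_k^{p+1}\ge\tfrac12\mu(B_{r/4}(x_*))\,\Theta_k\ge cr^n\Theta_k,\qquad\hbox{hence}\quad \Theta_k(x_k,r)\ge cr^\kappa\Theta_k.$$
The first alternative in \eqref{alt} cannot hold at $(x_k,r)$ for large $k$. Indeed, by (a), it would imply $\int_{B_{r/2}(x_k)}u_k^{p+1}\le Cr^{-2}\int_{B_2}u_k^2=o(\Theta_k)$. The second alternative gives $m_k(x_k,r)\ge cr^{\alpha/2}m_k$. Thus $c\le r^{\alpha/2}\log(1/r)$, which is false for small $r$. This proves \eqref{claim}. \qed

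\section{Proofs of Propositions \ref{P3} and \ref{P4} and of the theorems}

\begin{proof}[Proof of Proposition \ref{P3}]
Let $x\in\R^n_+$, $B=B_{x_n/4}(x)$ and $|y'-x'|\le x_n$. By the weak Harnack inequality, $u\ge c\fint_Bu$ in the ball of center $(y',x_n)$ and radius $x_n/2$. The Hopf barrier then gives $\fint_Bu\le Cx_nu_{x_n}(y',0)$. The same holds for $v$. By \eqref{int},
$$\fint_B\en\le C(u_{x_n}v_{x_n})(y',0),\qquad \fint_B\en\le Cx_n^{-\kappa}.$$
We cover the layer $\{|x'|<r,\ d/2\le x_n<d\}$ by such balls, with $d/8$-separated centers in the layer. Averaging the first inequality over $|y'-x'|<d/2$ and summing, we see that the integral of $\en$ over the layer is at most $Cd\,I(r+d)$. Summing over $d=2^{-i}\delta$, $i\ge0$, we get
\be{layer}
\int_{\{|x'|<r,\ 0<x_n<\delta\}}\en\le C\delta\,I(r+\delta),\qquad r,\delta>0.
\ee
The choice $r=\delta=R$ gives the first inequality in \eqref{bdy}.

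Next let $2\le r<r'\le3$ and $r''=(r+r')/2$. Take a cutoff function equal to $1$ on $\mathcal C_r$ and to $0$ on $\R^n_+\setminus\mathcal C_{r''}$, and use it to test $\operatorname{div}(\mathbb Te_n)=0$. Since $\mathbb T_{nn}=-u_{x_n}v_{x_n}$ on the boundary, we obtain, for $\delta\le(r'-r)/2$,
$$I(r)\le\frac C{r'-r}\int_{\mathcal C_{r''}}\en\le\frac C{r'-r}\bigl(\delta I(r')+\delta^{-\kappa}\bigr).$$
We choose $\delta=c(r'-r)$ with $c$ small. The iteration lemma gives $I(2)\le C$, and the second inequality in \eqref{bdy} follows by scaling.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P4}]
The assumption on $p$ means that $\kappa<n-1$. Let $\alpha=2/(p-1)$ and $L=\alpha(n-2-\alpha)$. Write $u=|x|^{-\alpha}w(t,\theta)$, with $t=\log|x|$ and $\theta\in\mathbb S_+=\mathbb S^{n-1}\cap\R^n_+$. Then $w=0$ on $\partial\mathbb S_+$ and
\be{EF}
w_{tt}+(n-\kappa)w_t+\Delta_\theta w-Lw+w^p=0.
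\ee
The function
$$H(t)=\int_{\mathbb S_+}\Bigl(\frac{|\nabla_\theta w|^2-w_t^2+Lw^2}2-\frac{w^{p+1}}{p+1}\Bigr)$$
satisfies $H(-\infty)=0$ and $H'=(n-\kappa)\int_{\mathbb S_+}w_t^2$. By \eqref{bdy} and Poincar\'e's inequality on $\mathbb S_+$,
\be{cyl}
\int_{T-2}^{T+2}\!\int_{\mathbb S_+}\bigl(w_t^2+|\nabla_\theta w|^2+w^2+w^{p+1}\bigr)\le Ce^{(\kappa+1-n)T}I(2e^{T+2})\le C.
\ee
Hence $H$ is bounded and $w_t\in L^2(\R\times\mathbb S_+)$.

Let $\phi=\theta_n$ and $Zw=\nabla_\theta\phi\cdot\nabla_\theta w-\frac{n-1}{p+1}\phi w$. The Hessian of $\phi$ is $-\phi$ times the metric, and $\nabla_\theta\phi$ is the inner unit normal on $\partial\mathbb S_+$. Integrating by parts as in \cite{BPV}, we find
$$-\int_{\mathbb S_+}(\Delta_\theta w-Lw+w^p)Zw=\frac12\int_{\partial\mathbb S_+}|\nabla_\theta w|^2+(n-1-\kappa)\int_{\mathbb S_+}\phi\Bigl(\frac{|\nabla_\theta w|^2}\kappa+\frac{(n-1)w^2}{2(p+1)}\Bigr).$$
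By \eqref{EF}, the left hand side equals $\int_{\mathbb S_+}(w_{tt}+(n-\kappa)w_t)Zw$. We multiply by $\chi(t-T)$, where $0\le\chi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$, and integrate by parts in $t$. Note that $\int_{\mathbb S_+}w_tZw_t=\frac{n-1}\kappa\int_{\mathbb S_+}\phi w_t^2$. Using \eqref{cyl}, we obtain
$$\int_{T-1}^{T+1}\!\int_{\partial\mathbb S_+}|\nabla_\theta w|^2\le C\Bigl(\int_{T-2}^{T+2}\!\int_{\mathbb S_+}w_t^2\Bigr)^{1/2}\to0\quad\hbox{as }T\to\infty.$$
In other words, $I(2R)-I(R)=o(R^{n-1-\kappa})$ as $R\to\infty$. Since $\kappa<n-1$, it follows that $I(R)=o(R^{n-1-\kappa})$. Then \eqref{cyl} shows that $H(\infty)=0$. Thus $H\equiv0$, so that $w_t\equiv0$ and $w\equiv w(-\infty,\cdot)=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $u$ be given by Proposition \ref{P1}. The function $(t,x)\mapsto u(\rho_{-t}x)$ solves \eqref{eq} in $\R\times\R^N_+=\R^{N+1}_+$ and has the stated properties. For $n>N+1$ we add dummy tangential variables. Taking both components equal to this function gives a solution of \eqref{sys}.
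\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
In case (i), Propositions \ref{P2} and \ref{P3} give $I(R)\le CR^{2-\kappa}$, where $\kappa>2$. Letting $R\to\infty$, we get $u_{x_n}v_{x_n}=0$ on the boundary, which contradicts Hopf's lemma. In case (ii), we have $u=v$, and we may assume $n\ge4$ by adding dummy variables. Since $p>5\ge(n+1)/(n-3)$, the result follows from Propositions \ref{P2}, \ref{P3} and \ref{P4}.
\end{proof}

\end{document}
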